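\documentclass[10pt,reqno]{amsart}
\usepackage[letterpaper,hmargin=1in,top=1in,bottom=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Op}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
\large\bf Quantitative two moment theorem for invariant statistics of Wigner matrices
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
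\end{center}

\vspace{0.6cm}
\begin{center}
\begin{minipage}{0.8\textwidth}\footnotesize
We prove a comparison theorem for all smooth conjugation invariant statistics of a family of $N\times N$ Wigner or i.i.d.\ matrices. The entries may be discrete, and only two moments need to match the Gaussian ones. Up to any prescribed power of $1/N$, such a statistic has the same expectation as in the Gaussian ensemble reweighted by a function of finitely many traces. The weight does not depend on the statistic. For non-degenerate entry laws we compute its leading term. The resulting error is $O(N^{-1})$ if the third moments of the diagonal entries vanish, and of exact order $N^{-1/2}$ otherwise. We apply the theorem to the eigenvalues of arbitrary matrix-valued polynomials in these matrices, down to the scale of the eigenvalue spacing. The proof uses neither Dyson Brownian motion nor a local law.
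\end{minipage}
\end{center}

\vspace{1em}

\section{Introduction and main result}

Linear eigenvalue statistics, eigenvalue gaps and singular values are all unchanged by a change of orthonormal basis. The law of a matrix with independent entries has this symmetry only in the Gaussian case. We show that the symmetry of the statistic alone forces universality, to every order in $1/N$, once finitely many traces are accounted for. The following model lets us treat Hermitian and non-Hermitian matrices together.

\begin{defn}[Wigner tuple]\label{def:W}
Fix $r\ge1$ and signs $\varsigma_1,\dots,\varsigma_r\in\{\pm1\}$. Let $\mathcal V_N$ be the space of tuples $X=(X^1,\dots,X^r)$ of real $N\times N$ matrices with $(X^\alpha)^T=\varsigma_\alpha X^\alpha$. A \emph{site} is a pair $e=(a,b)$ with $a\le b$, and we put $\xi_e=\sqrt N(X^\alpha_{ab})_{\alpha\le r}$.

Let $h_o,h_d$ be fixed centered random vectors in $\R^r$ with all moments finite, such that $\E h_oh_o^T=I$ and $h_d^\alpha=0$ whenever $\varsigma_\alpha=-1$. A \emph{Wigner tuple} is a random $X\in\mathcal V_N$ whose $\xi_e$ are independent, distributed as $h_o$ off the diagonal and as $h_d$ on it. The \emph{Gaussian tuple} $Z$ has Gaussian $h_o,h_d$ with $\E h_dh_d^T=2I_+$, where $I_+$ projects on the coordinates with $\varsigma_\alpha=1$.

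A function $F$ on $\mathcal V_N$ is \emph{invariant} if $F(OX^1O^T,\dots,OX^rO^T)=F(X)$ for all $O\in O(N)$.
\end{defn}

Real symmetric Wigner matrices have $r=1$. With signs $(1,-1)$, a complex Hermitian Wigner matrix is $(X^1+\ii X^2)/\sqrt2$ and a real i.i.d.\ matrix is $(X^1+X^2)/\sqrt2$. A complex i.i.d.\ matrix needs $r=4$. (Complex entries $h$ are assumed to satisfy $\E h^2=0$.) In these examples $Z$ gives the GOE, the GUE and the Ginibre ensembles. Independent families are obtained by concatenation.

\subsection{Reference review on universality and its rates}

On the global scale, the fluctuations of $\tr f(H)$ for a Wigner matrix $H$ are Gaussian. Their mean and variance depend on the fourth moment of the off-diagonal entries and on the variance of the diagonal ones \cite{KKP,BY,LP}. Bao and He \cite{BH} found the speed of this convergence in Kolmogorov--Smirnov distance. It is $N^{-1+\epsilon}$, unless the third moment of the diagonal entries enters through $\tr H$, in which case it is $N^{-1/2+\epsilon}$. Their result is the starting point of the present work. Erd\H os and Kolupaiev \cite{EK} recently computed non-Gaussian corrections for resolvent traces on mesoscopic scales. Their proof matches many moments, and for this reason excludes finitely supported entries.

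On the microscopic scale, the Lindeberg method \cite{Cha} yields the four moment theorem of Tao and Vu \cite{TV} and the Green function comparison theorem \cite{EYY}. The dependence on the fourth moment is real \cite{TV2}. Universality under two moments has therefore required a second ingredient, adapted to the statistic at hand. Examples are Dyson Brownian motion \cite{ESY}, exact formulas for ensembles with a Gaussian part \cite{MO,Him}, and the characterization of the sine process by loop equations \cite{BoH}. These approaches rely on local laws. The rates obtained so far include $N^{-1/2+\epsilon}$ for bulk gaps \cite{Zha} and $N^{-1/3+\epsilon}$ at the edge \cite{SX}.

For polynomials in several matrices, local laws were proved in \cite{EKN} under a stability condition, and perturbative universality in \cite{FG}. Guionnet, Huang and Wang \cite{GHW} have now proved convergence to the sine process for noncomposite scalar polynomials, at all but finitely many bulk energies. Their theorem gives no rate. It leaves aside composite polynomials, the exceptional energies and the edges. This picture suggests three questions.

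\smallskip
\textit{Question 1}: Is there one comparison theorem, needing only two moments, for all invariant statistics?

\textit{Question 2}: Where exactly do the higher moments enter, and to what precision can their effect be described?

\textit{Question 3}: Is the dichotomy between $N^{-1/2}$ and $N^{-1}$ in \cite{BH} a feature of linear statistics, or of the ensemble?
\smallskip

We answer all three for smooth statistics.

\subsection{Main result}

We measure smoothness in the way customary for the Lindeberg method. A \emph{hybrid} is a random element of $\mathcal V_N$ with independent sites, in which the law of each $\xi_e$ is a convex combination of its laws under $X$ and $Z$. The combination may depend on $e$. We also allow one $\xi_e$ to be rescaled by a deterministic factor in $[0,1]$. Let $\|F\|_{M,q}$ be the supremum, over all hybrids, of the $L^q$ norms of $F$ and of its partial derivatives of order at most $M$ in the entries $X^\alpha_{ab}$. Put $\|F\|_M=\|F\|_{M,4}$.

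\begin{thm}\label{thm:main}
Let $X$ be a Wigner tuple and let $D>0$. There are constants $M,C$ and a function $\rho_N$ of the traces $\tr X^{\alpha_1}\cdots X^{\alpha_k}$, $k\le M$, with $|\rho_N|\le N^C$ and $\E|\rho_N(Z)|\le C$, such that
\begin{equation}\label{main}
\big|\E F(X)-\E\,\rho_N(Z)F(Z)\big|\le CN^{-D}\|F\|_M
\end{equation}
for every invariant $F\in C^M(\mathcal V_N)$.
\end{thm}

We now describe the leading term of $\rho_N$. Let $\kappa$ be the fourth cumulant tensor of $h_o$, and let $\Sigma=\E h_dh_d^T$. Consider vectors $u$ in the range of $I_+$, and symmetric $r\times r$ matrices $U$ commuting with $I_+$. Set
\begin{gather*}
y_u=\frac1{\sqrt2}\sum_\alpha u_\alpha\tr X^\alpha,\qquad
y_U=\frac12\sum_{\alpha,\beta}U_{\alpha\beta}\tr X^\alpha(X^\beta)^T,\\
y_*=\frac18\sum_{\alpha,\beta,\alpha',\beta'}\kappa_{\alpha\beta\alpha'\beta'}\tr X^\alpha(X^\beta)^TX^{\alpha'}(X^{\beta'})^T .
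\end{gather*}
Choose orthonormal eigenbases of the quadratic forms $u\mapsto\frac12\var(u\cdot h_d)$ and $U\mapsto\frac12\var(h_o\cdot Uh_o)$, using the Hilbert--Schmidt product for $U$. List the corresponding polynomials as $y_j$ and the eigenvalues as $\sigma_j^2$. Put $\mu_j=0$ if $y_j=y_u$, and $\mu_j=\frac12\tr U(\Sigma-2I_+)$ if $y_j=y_U$. Put $\mu_*=\frac18\sum\kappa_{\alpha\beta\alpha'\beta'}^2$, where the sum is restricted to $\varsigma_\alpha\varsigma_\beta\varsigma_{\alpha'}\varsigma_{\beta'}=1$. We call $X$ \emph{non-degenerate} if all $\sigma_j^2>0$.

The Wick ordering of a polynomial $p$ on $\mathcal V_N$ is $\wick p(x)=\E\,p(x+\ii Z)$. Let $Y_j=\wick{y_j}$ and $Y_*=\wick{y_*}$, and let $Y$ be the vector of all these. Fix an even smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $s\in[0,1]$ let $q_{j,s}$ be the normal density with mean $s\mu_j$ and variance $v_j(s)=1-s+s\sigma_j^2$. For a constant $A$, define
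\begin{equation}\label{w}
w_s=\chi\Big(\frac{|Y|^2}{A\log N}\Big)\exp\Big(sY_*-\frac{s^2\mu_*}2\Big)\prod_j\frac{q_{j,s}(Y_j)}{q_{j,0}(Y_j)} .
\end{equation}
Finally, let $\mathcal X=0$ if $\E h_d^{\otimes3}=0$ and $\mathcal X=1$ otherwise, and put $\eps_N=\mathcal XN^{-1/2}+N^{-1}$.

\begin{thm}\label{thm:explicit}
Let $X$ be non-degenerate and let $A$ be large enough in terms of $D$. In Theorem \ref{thm:main} one can take $\rho_N\ge0$ with $\E|\rho_N(Z)-w_1(Z)|\le C\eps_N$. In particular, for invariant $F$,
\begin{equation}\label{explicit}
\big|\E F(X)-\E\,w_1(Z)F(Z)\big|\le C\eps_N\|F\|_\infty+CN^{-D}\|F\|_M .
\end{equation}
\end{thm}

\begin{thm}\label{thm:lower}
For every non-degenerate $X$ with $\mathcal X=1$, there is an invariant $F$, bounded together with each of its derivatives uniformly in $N$, for which the left side of \eqref{explicit} is at least $cN^{-1/2}$. There is also a non-degenerate $X$ with $\mathcal X=0$, and such an $F$, for which it is at least $cN^{-1}$.
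\end{thm}

\begin{rem}
(i) For one real symmetric matrix, $w_1$ involves only $\tr X$, $\tr X^2$ and $Y_*=\frac\kappa8\wick{\tr X^4}$. Non-degeneracy then means that $\E h_d^2>0$ and that $h_o^2$ is not constant. Random sign matrices are degenerate. They are covered by Theorem \ref{thm:main}, and there $\rho_N$ may change sign.

(ii) If $\kappa=0$ and $\Sigma=2I_+$, then $w_1$ is just the cutoff. In that case \eqref{explicit} compares $X$ with $Z$ itself, at the optimal rate, whatever the third moments of $h_o$ are.
\end{rem}

We turn to spectral statistics. By a \emph{polynomial} we mean a fixed noncommutative polynomial in $x_1,\dots,x_r$ whose coefficients are complex square matrices of a fixed size. The involution is $x_\alpha^*=\varsigma_\alpha x_\alpha$. For a self-adjoint polynomial $P$, let $\lambda_i$ be the eigenvalues of $P(X)$, and put
\[
\omega_{P,E,\ell}(X)=\frac1N\sum_i\frac1{|\lambda_i-E|+\ell}.
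\]
Below, $f_1,\dots,f_k\in C_c^\infty(\R)$ are fixed. The real function $\Phi$ is smooth, and is bounded together with each of its derivatives uniformly in $N$.

\begin{thm}\label{thm:herm}
Let $P_1,\dots,P_k$ be self-adjoint polynomials. Let $E_m=O(1)$ and $\ell_m\in[N^{-1},1]$, possibly depending on $N$, and let
\[
F=\Phi\Big(\tr f_1\Big(\frac{P_1-E_1}{\ell_1}\Big),\dots,\tr f_k\Big(\frac{P_k-E_k}{\ell_k}\Big)\Big).
\]
Suppose that the Gaussian tuple satisfies $\omega_{P_m,E_m,\ell_m}(Z)\prec1$ for each $m$. Then every Wigner tuple $X$ satisfies the same bounds, and
\[
\E F(X)=\E\,\rho_N(Z)F(Z)+O(N^{-D+1})
\]
with $\rho_N$ as in Theorem \ref{thm:main}. If $X$ is non-degenerate and $A$ is large, then $\E F(X)=\E\,w_1(Z)F(Z)+O(\eps_N)$.
\end{thm}

The hypothesis is only an upper bound on the density of states of the Gaussian model. It holds at every energy for the GOE and GUE, and in the bulk wherever the local law of \cite{EKN} applies. It does not distinguish between bulk points, edges and cusps. For empirical local statistics, we need neither this hypothesis nor the weight.

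\begin{thm}\label{thm:self}
Let $P$ be any self-adjoint polynomial, let $\mathcal I$ be a bounded interval, and let
\[
\bar F=\int_{\mathcal I}\Phi\big(\tr f_1(N(P-E)),\dots,\tr f_k(N(P-E))\big)\,\dd E .
\]
If $\bar F(Z)-c_N\to0$ in probability for some numbers $c_N$, then $\bar F(X)-c_N\to0$ in probability for every Wigner tuple $X$.
\end{thm}

Finally, let $Q$ be any polynomial, and let $\mathcal C=\{|z-z_0|=R\}$ with $z_0,R=O(1)$ possibly depending on $N$. The eigenvalues of $Q(X)$ inside $\mathcal C$ are encoded by their power sums. We put
\[
p_m=\sum_{\lambda_i\text{ inside }\mathcal C}\Big(\frac{\lambda_i-z_0}R\Big)^m,\qquad
\Omega=\sup_{z\in\mathcal C}\frac1N\tr|Q-z|^{-1}.
\]

\begin{thm}\label{thm:nonherm}
Let $F=\Phi(p_0,\dots,p_k)$. For every $D$ there is $\delta>0$ such that, with $\rho_N$ as in Theorem \ref{thm:main},
\[
\big|\E F(X)-\E\,\rho_N(Z)F(Z)\big|\le C\,\E\big[|\rho_N(Z)|\,\mathbf 1(\Omega(Z)>N^\delta)\big]+CN^{-D+1}.
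\]
\end{thm}

The right side refers only to the Gaussian model; see Remark \ref{rem:gin}. In particular, no least singular value estimate for $Q(X)-z$ is needed.

\begin{rem}
These are comparison theorems. They reduce questions about $X$ to the Gaussian tuple, and unlike \cite{GHW} they do not identify the Gaussian limits. For a single Wigner matrix, Theorem \ref{thm:self} gives a new proof of a known form of universality. Our errors are measured on smooth test functions, so the Kolmogorov--Smirnov bounds of \cite{BH} are not a special case.
\end{rem}

\subsection*{Organization}
Section \ref{s:heur} explains the method, and Section \ref{s:pre} collects the tools. Section \ref{s:main} deduces Theorems \ref{thm:main} and \ref{thm:explicit} from Proposition \ref{pro:score}, which is proved in Section \ref{s:score}. Section \ref{s:spec} treats spectral statistics, and Section \ref{s:lower} the lower bounds. Two estimates on traces are proved in the appendices.

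\subsection*{Notations and Conventions}
Throughout, $N$ is large. Constants may depend on the laws of $h_o,h_d$ and on fixed parameters, but not on $N$ or on matrix indices. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $\zeta\prec x$ if, for each $\epsilon>0$, the bound $|\zeta|\le N^\epsilon x$ has overwhelming probability. The operator, Hilbert--Schmidt and trace norms of a matrix are $\|\cdot\|$, $\|\cdot\|_{\rm HS}$ and $\|\cdot\|_{\rm tr}$.

\section{Heuristics, proof strategy, and novelties}\label{s:heur}

In this section we take one real symmetric matrix.

\textbf{Where the Lindeberg method stops.}
Interpolate between $Z$ and $X$, and let $\Lambda_s$ be the expectation at time $s$. To leading orders,
\[
\frac{\dd}{\dd s}\Lambda_s(F)\approx\frac{\E h_o^3}{6N^{3/2}}\sum_{a<b}\Lambda_s(\partial_{ab}^3F)+\frac{\kappa}{24N^2}\sum_{a<b}\Lambda_s(\partial_{ab}^4F)+\text{diagonal terms}.
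\]
For a microscopic statistic all derivatives are of order one. The two terms are then of apparent size $N^{1/2}$ and $1$, which is why four moments are usually matched.

\textbf{A few Gaussian rows.}
Replacing a bounded set $S$ of rows and columns by Gaussian ones changes only $O(N)$ entries. Two matching moments make the cost $O(N^{-1/2})$, and this cost can itself be expanded to any order. After the replacement, the law is exactly invariant under the group $O(S)$. Since $F$ is invariant too, its expected derivatives with indices in $S$ form an invariant tensor. Such tensors are sums over pairings. Thus $\partial_{ab}^3$ drops out, and $\partial_{ab}^4$ may be replaced by
\[
3N^{-4}(\tr\partial^2)^2+6N^{-4}\tr\partial^4,\qquad\partial=(\partial_{ab}).
\]
This is the main new step. It uses nothing about $F$ except its symmetry. Gaussian rows are a familiar device for random determinants \cite{NV}. The smallness of terms with an unmatched index is known for products of Green function entries, where it comes from resolvent identities \cite{BH,SX}.

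\textbf{An approximate score.}
Under the Gaussian law, integration by parts turns $N^{-k}\tr\partial^k$ into multiplication by $\wick{\tr X^k}$. Under $\Lambda_s$ this persists up to a triangular change of basis, and up to errors to which the previous step applies again. Iteration gives
\[
\frac{\dd}{\dd s}\Lambda_s(F)=\Lambda_s(\widetilde W_sF)+O(N^{-D}),
\]
with a polynomial $\widetilde W_s$ in finitely many traces. Since $\widetilde W_s$ is invariant, we can integrate this equation as if $\widetilde W_s$ were the logarithmic derivative of a density. No such density need exist, as $X$ and $Z$ may be mutually singular. The form of the answer recalls small subgraph conditioning \cite{Jan} and the invariant low-degree likelihood ratios of \cite{KMW}.

For degenerate laws $\widetilde W_s$ blows up at $s=1$, and we extrapolate from $s<1$. A second order extrapolation in the size of a Gaussian component appears in \cite{CEK}.

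\textbf{Spectral statistics without a local law.}
To bound $\|F\|_M$ we need upper bounds on the entries of a linearized resolvent, but not their asymptotics. By the Schur complement formula, all its diagonal blocks have nearly the same inverse. A bound on $\omega$ shows that one block is bounded, hence all of them are. Since $\omega$ is invariant, that bound can be built into $F$ as a cutoff.

\section{Preliminaries}\label{s:pre}

Let $\partial_e$ be the vector of partial derivatives in the free entries at the site $e$. Let $\partial^\alpha_{ab}$ be the derivative of the $\alpha$th matrix in the direction $e_ae_b^T+\varsigma_\alpha e_be_a^T$. For $a<b$ this is $\partial/\partial X^\alpha_{ab}$. For $a=b$ it is twice that derivative if $\varsigma_\alpha=1$, and zero otherwise. The tuple $\partial=(\partial^\alpha_{ab})$ has the same symmetries as $X$.

A \emph{basic trace} is one of the $y_j$, or a trace $\tr X^{\alpha_1}\cdots X^{\alpha_k}$ with $k\ge3$. Every trace of length one or two is a linear combination of the $y_j$. A \emph{diagram} $\gamma$ is a formal product of basic traces, possibly empty, and $|\gamma|$ is its degree. We put
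\[
T_\gamma=\wick{\gamma},\qquad\tau_\gamma=\gamma(N^{-1}\partial),\qquad\tau_j=y_j(N^{-1}\partial),\qquad\tau_*=y_*(N^{-1}\partial).
\]
Each $T_\gamma$ is a polynomial in traces of length at most $|\gamma|$. Wick ordering commutes with derivatives and factorizes over sites. At one site it is determined by
\begin{equation}\label{wickgen}
\wick{e^{\vartheta\cdot\xi_e}}=e^{\vartheta\cdot\xi_e}/\mathsf M_e^Z(\vartheta).
\end{equation}
Here and below, $\mathsf M(t)=\E e^{t\cdot\xi_e}$ is a moment generating function, regarded as a formal power series, and a superscript indicates the ensemble. The following form of the cumulant expansion is the only expansion we need.

\begin{lem}\label{lem:site}
Let $\Lambda,\Lambda'$ be the expectations of two hybrids with no rescaled site, which differ at most at the site $e$. Let $\mathsf M,\mathsf M'$ be their generating functions at $e$. For a fixed polynomial $p$ and $m\ge1$, let $\mathcal K$ be the part of degree less than $m$ of $(p(\nabla)\mathsf M')/\mathsf M$, evaluated at $N^{-1/2}\partial_e$. Then for every $H\in C^m(\mathcal V_N)$,
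\[
\Lambda'\big(p(\xi_e)H\big)=\Lambda(\mathcal KH)+O\big(N^{-m/2}\|H\|_{m,2}\big).
\]
The same holds if both expectations carry an additional fixed polynomial in other $\xi_{e'}$.
\end{lem}

\begin{proof}
Taylor expand both sides around $\xi_e=0$, keeping derivatives of $H$ of total order less than $m$. Averaging over $\xi_e$ gives the series $p(\nabla)\mathsf M'$ on the left, and the product of $\mathsf M$ with the series defining $\mathcal K$ on the right. These agree below degree $m$. The integral remainders contain $N^{-m/2}$, a polynomial in the $\xi$'s, and a derivative of order $m$ at a hybrid with $\xi_e$ rescaled. Cauchy--Schwarz bounds them.
\end{proof}

As in \cite{KY}, we interpolate by mixtures. Let $\Lambda_s$ be the expectation for the hybrid in which each site has its law under $X$ with probability $s$, and its law under $Z$ otherwise. The next two lemmas are proved in the appendices.

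\begin{lem}\label{lem:mom}
For fixed $\gamma,M,q$ we have $\|T_\gamma\|_{M,q}\le C$.
\end{lem}

\begin{lem}\label{lem:tail}
For every $D$ and all large enough $A$, we have $\Lambda_s\big(\mathbf 1(|Y|^2>A\log N)\big)\le N^{-D}$ uniformly in $s\in[0,1]$.
\end{lem}

We also use three standard facts.

\smallskip
(F1) \emph{Norms and quadratic forms} \cite{BK}. Uniformly over hybrids, $\max_\alpha\|X^\alpha\|\le C$ with overwhelming probability. If $(x_b,x_b')$ are independent pairs of centered variables with bounded moments, and $\mathsf m$ is a matrix independent of them, then $\sum_{b,c}\mathsf m_{bc}(x_bx'_c-\E x_bx'_c)\prec\|\mathsf m\|_{\rm HS}$.

(F2) \emph{Invariant tensors} \cite{Wey}. An $O(n)$-invariant tensor $t(i_1,\dots,i_{2k})$ is a linear combination of the tensors $\prod_{\{l,l'\}\in\pi}\delta_{i_li_{l'}}$, where $\pi$ runs over the pairings of $\{1,\dots,2k\}$.

(F3) \emph{Linearization} \cite{And}, \cite[Section 2.1]{GHW}. Every polynomial can be written as $Q=L_{11}-L_{12}L_{22}^{-1}L_{21}$, where $L=(L_{ij})=A_0+\sum_\alpha A_\alpha x_\alpha$ has degree one and $L_{22}^{-1}$ is a polynomial. If $Q$ is self-adjoint, $L$ can be taken self-adjoint. (The construction is the same for matrix coefficients.) Let $J$ be the projection on the first block. Since $\det L_{22}(X)$ is constant, $\det(L(X)-zJ)$ is a constant multiple of $\det(Q(X)-z)$.

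\section{Proof of Theorems \ref{thm:main} and \ref{thm:explicit}}\label{s:main}

Put $\theta_j=\sigma_j^2-1$ and $\nu_s=\min(1,\min_jv_j(s))$. Then $\nu_s$ is nonincreasing and $\nu_s\ge1-s$. Apart from the cutoff, the logarithmic derivative of $w_s$ is
\begin{equation}\label{W}
W_s=Y_*-s\mu_*+\sum_j\Big(\mu_j\frac{Y_j-s\mu_j}{v_j(s)}+\frac{\theta_j}2\,\frac{(Y_j-s\mu_j)^2-v_j(s)}{v_j(s)^2}\Big).
\end{equation}

\begin{pro}\label{pro:score}
{\rm(i)} For each $K$ there are $M,C$ such that $|\frac{\dd^K}{\dd s^K}\Lambda_s(F)|\le C\|F\|_{M,2}$ for all invariant $F$ and all $s\in[0,1]$.

{\rm(ii)} For each $D$ there are $M,C$ and $\delta>0$ with the following property. For $\nu_s\ge N^{-\delta}$ there is a polynomial $V_s=\sum_{|\gamma|\le M}c_\gamma(s)T_\gamma$, with real continuous coefficients satisfying $|c_\gamma(s)|\le C\nu_s^{-M}$, such that for all invariant $F$,
\[
\Big|\frac{\dd}{\dd s}\Lambda_s(F)-\Lambda_s\big((W_s+\eps_NV_s)F\big)\Big|\le CN^{-D}\|F\|_{M,2}.
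\]
\end{pro}

We first integrate this equation.

\begin{lem}\label{lem:int}
Fix $D$, and let $A$ be large. There are $M,C$ and $\delta>0$ such that, whenever $\nu_t\ge N^{-\delta}$, some function $\rho^t$ of the traces of length at most $M$ satisfies $0\le\rho^t\le N^C$ and
\begin{equation}\label{int}
|\Lambda_t(F)-\Lambda_0(\rho^tF)|\le CN^{-D}\|F\|_M\ \text{ for invariant }F,\qquad
\Lambda_0|\rho^t-w_t|\le C\eps_N\nu_t^{-C}.
\end{equation}
\end{lem}

\begin{proof}
Take $A$ as in Lemma \ref{lem:tail} with exponent $2D$, and let $\chi_1$ be the cutoff in \eqref{w}. If $\sigma_j>0$, then $v_j$ is bounded below. If $\sigma_j=0$, then $\theta_j=-1$ and $v_j(s)=1-s$, and completing the square bounds the $j$th term of \eqref{W} above by $\mu_j^2/2+1/(2v_j(s))$. Hence, for $s\le t$ and $\nu_t\ge N^{-1}$,
\begin{equation}\label{C0}
\exp\int_s^tW_u\,\dd u\le\nu_t^{-C}e^{C(1+|Y|^2)}\le N^{C_0}\quad\text{on the support of }\chi_1 .
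\end{equation}
The constant $C_0$ depends only on $A$ and on the entry laws.

Now apply Proposition \ref{pro:score}(ii) with $D+C_0+1$ in place of $D$. This fixes $M$ and $V_s$. Define
\[
\chi_2=\prod_{|\gamma|\le M}\chi(N^{-1/8}T_\gamma),\qquad
\rho_{s,t}=\chi_1\chi_2\exp\int_s^t(W_u+\eps_NV_u)\,\dd u,\qquad\rho^t=\rho_{0,t}.
\]
For small $\delta$ we have $\eps_N|V_u|\le1$ on the support of $\chi_2$. Each derivative of $\rho_{s,t}$ of order at most $M$ is therefore bounded by $N^{C_0}\nu_t^{-C}$ times a fixed polynomial in the absolute values of the $T_\gamma$ and their derivatives. We decrease $\delta$ so that $\nu_t^{-C}\le N$. Lemma \ref{lem:mom} and H\"older's inequality then give $\|\rho_{s,t}F\|_{M,2}\le CN^{C_0+1}\|F\|_M$.

The function $\rho_{s,t}F$ is invariant, and $\partial_s\rho_{s,t}=-(W_s+\eps_NV_s)\rho_{s,t}$. So the proposition gives
\[
\frac{\dd}{\dd s}\Lambda_s(\rho_{s,t}F)=O(N^{-D}\|F\|_M).
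\]
Integrating over $[0,t]$ compares $\Lambda_t(\chi_1\chi_2F)$ with $\Lambda_0(\rho^tF)$. The cutoffs on the left are removed by Cauchy--Schwarz and Lemmas \ref{lem:mom} and \ref{lem:tail}. This proves the first bound.

For the second, put $\bar V=\int_0^tV_u\,\dd u$. Then $\rho^t=\chi_2w_te^{\eps_N\bar V}$, so $|\rho^t-\chi_2w_t|\le C\eps_N\rho^t(1+\bar V^2)$. The first bound with $F=1+\bar V^2$, together with Lemma \ref{lem:mom}, gives $\Lambda_0(\rho^t(1+\bar V^2))\le C\nu_t^{-2M}$. Finally, $w_t\le N^{C_0}$ by \eqref{C0}, and $\chi_2=1$ with overwhelming probability.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:explicit}]
Taking $F=1$ in \eqref{int} gives $\Lambda_0(\rho^t)=1+O(N^{-D})$. If $X$ is non-degenerate, $\nu_1$ is a positive constant, and $\rho_N=\rho^1$ proves both theorems.

In general, let $\delta$ be as in Lemma \ref{lem:int}, put $h=N^{-\delta}$, and fix an integer $K>D/\delta$. By Proposition \ref{pro:score}(i), after increasing $M$, the $K$th finite difference of $s\mapsto\Lambda_s(F)$ with step $h$ is $O(h^K\|F\|_M)$. That is,
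\[
\Lambda_1(F)=\sum_{k=1}^K(-1)^{k-1}\binom Kk\Lambda_{1-kh}(F)+O(N^{-D}\|F\|_M).
\]
Since $\nu_{1-kh}\ge h$, we may take $\rho_N=\sum_{k=1}^K(-1)^{k-1}\binom Kk\rho^{1-kh}$.
\end{proof}

\section{Proof of Proposition \ref{pro:score}}\label{s:score}

Fix $s$ and write $\Lambda=\Lambda_s$. Let $\mathsf M_e$ be its generating function at $e$. All bounds are uniform in $s$.

The \emph{size} of a differential operator with constant coefficients is the sum of the absolute values of its coefficients. We write $\Op(x)$ for such an operator of bounded order and of size $O(x)$. Let $\mathcal A,\mathcal B$ be sums of such operators and of multiplications by polynomials. We write
\[
\mathcal A\equiv\mathcal B+\Op(x)
\]
if for every $D$ there are $M$ and an operator $\mathcal R=\Op(x)$ such that, for all invariant $F$,
\[
\Lambda(\mathcal AF)=\Lambda((\mathcal B+\mathcal R)F)+O(N^{-D}\|F\|_{M,2}).
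\]
The order of $\mathcal R$ and the constants may depend on $D$. We call errors of the last kind \emph{negligible}. Since $D$ is arbitrary, polynomially many such relations may be added.

For fixed labels $\alpha_1,\dots,\alpha_k$ and $\mathbf i=(a_1,b_1,\dots,a_k,b_k)$, put $\partial_{\mathbf i}=\partial^{\alpha_1}_{a_1b_1}\cdots\partial^{\alpha_k}_{a_kb_k}$. An index is \emph{odd} if it occurs an odd number of times in $\mathbf i$. The number of odd indices is even.

\subsection{Gaussian rows}

Let $S$ be a set of indices of bounded size. Let $\Lambda^S$ be obtained from $\Lambda$ by making every site that meets $S$ Gaussian. This law is invariant under conjugation by $O(S)$, the orthogonal group acting on the coordinates in $S$.

\begin{lem}\label{lem:rows}
For every $D$ there is $m$ such that, for all $H\in C^{2m}(\mathcal V_N)$,
\[
\Lambda(H)=\Lambda^S(\mathcal RH)+O(N^{-D}\|H\|_{2m,2}).
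\]
Here $\mathcal R$ is the part of order less than $m$ of a product $\prod_{a\in S}\mathcal R_a\prod_{e\subset S}\mathcal K_e$. The factor $\mathcal K_e$ involves only the site $e$. It is $1+\Op(N^{-3/2})$ if $e$ is off-diagonal, and $1+\Op(N^{-1})$ otherwise. The factor $\mathcal R_a$ involves only the sites joining $a$ to indices outside $S$, and
\begin{equation}\label{Ra}
\mathcal R_a=1+N^{-3/2}\sum_{c\notin S}\mathcal C_{ac}+\Op(N^{-1}),
\end{equation}
where $\mathcal C_{ac}=\Op(1)$ is homogeneous of order three at the site $\{a,c\}$. The same statements hold with $\Lambda$ and $\Lambda^S$ exchanged.
\end{lem}

\begin{proof}
Let $\mathcal K_e$ be the part of order less than $m$ of $(\mathsf M_e/\mathsf M^Z_e)(N^{-1/2}\partial_e)$. Then $\mathcal K_e-1$ starts at order three off the diagonal, and at order two on it. There are $O(N)$ off-diagonal sites and $O(1)$ diagonal sites meeting $S$. Hence, in a product of $\mathcal K_e$ over any set of these sites, the terms of order $j$ have size $O(N^{j/3-j/2})=O(N^{-j/6})$.

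Replace the sites one at a time using Lemma \ref{lem:site}, and discard the terms of order at least $m$ after each step. Each step costs $O(N^{-m/6}\|H\|_{2m,2})$, so $m\ge6(D+1)$ suffices. Grouping the sites as stated gives the form of $\mathcal R$. In $\mathcal R_a$, a single term of order at least four, or a product of at least two nonconstant terms, contributes size $O(N^{-1})$ in total. The reverse direction is identical.
\end{proof}

\begin{lem}\label{lem:odd}
If $\mathbf i$ has $o\ge2$ odd indices, then $\partial_{\mathbf i}\equiv\Op(N^{-\max(3,o)/2})$.
\end{lem}

\begin{proof}
Let $S$ be the set of odd indices, and apply Lemma \ref{lem:rows} to $H=\partial_{\mathbf i}F$. Changing the sign of the basis vector $e_a$, for $a\in S$, preserves both $\Lambda^S$ and $F$. Hence $\Lambda^S(\partial_{\mathbf j}F)=0$ whenever some $a\in S$ is odd in $\mathbf j$. We may therefore replace $\mathcal R$ by the sum $\mathcal R'$ of its monomials that contain every $a\in S$.

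Each factor $\mathcal R_a-1$ has size $O(N^{-1/2})$ and contains one element of $S$. Each factor $\mathcal K_e-1$ has size $O(N^{-1})$ and contains at most two. So $\mathcal R'=\Op(N^{-o/2})$. Returning to $\Lambda$ multiplies this by $1+\Op(N^{-1/2})$. We obtain $\partial_{\mathbf i}\equiv\Op(N^{-o/2})$, which settles $o\ge4$.

If $S=\{a,b\}$, the same description gives
\[
\mathcal R'=N^{-3}\sum_{c,d\notin S,\ c\ne d}\mathcal C_{ac}\mathcal C_{bd}+\Op(N^{-3/2}).
\]
The explicit sum has size $O(N^{-1})$, so this form is preserved on returning to $\Lambda$. In $\mathcal C_{ac}\mathcal C_{bd}\partial_{\mathbf i}$ the indices $c$ and $d$ are odd. The bound already proved gains a further factor $N^{-1}$ on these terms.
\end{proof}

For a pairing $\pi$ of $\{1,\dots,2k\}$, put $\tau^\pi=N^{-k}\sum_{\mathbf j}\partial_{\mathbf j}$, where $\mathbf j$ runs over the tuples that are constant on each pair. This is a product of traces of $N^{-1}\partial$, and hence a linear combination of the $\tau_\gamma$ with $|\gamma|=k$.

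\begin{lem}\label{lem:rot}
We have $\partial_{\mathbf i}\equiv\sum_\pi\tau^\pi+\Op(N^{-1})$, where the sum is over the pairings on whose pairs $\mathbf i$ is constant.
\end{lem}

\begin{proof}
Choose distinct indices $c_1,\dots,c_k$, and let $S$ consist of these and the indices in $\mathbf i$. Since $F$ and $\Lambda^S$ are invariant, the tensor $t(\mathbf j)=\Lambda^S(\partial_{\mathbf j}F)$, $\mathbf j\in S^{2k}$, is $O(S)$-invariant. Let $\mathbf j_\pi$ take the value $c_l$ on the $l$th pair of $\pi$. In the expansion (F2) the coefficient of $\pi$ must be $t(\mathbf j_\pi)$, because no other pairing contributes at $\mathbf j_\pi$. Thus
\[
\Lambda^S(\partial_{\mathbf i}F)=\sum_\pi\Lambda^S(\partial_{\mathbf j_\pi}F).
\]
Convert both sides to $\Lambda$ by Lemma \ref{lem:rows}. The cubic terms in \eqref{Ra} create an odd index $c\notin S$, so they contribute $\Op(N^{-2})$ by Lemma \ref{lem:odd}. Hence $\partial_{\mathbf i}\equiv\sum_\pi\partial_{\mathbf j_\pi}+\Op(N^{-1})$. Averaging over $c_1,\dots,c_k$ turns $\partial_{\mathbf j_\pi}$ into $\tau^\pi+\Op(N^{-1})$.
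\end{proof}

\subsection{Power counting}

Let $\mathcal G$ be a fixed multigraph without isolated vertices; loops are allowed. Each edge $B$ carries an integer $n_B\ge2$, and we assume $n_B\ge3$ on every component that is a tree. Call a vertex odd if the sum of the $n_B$ over the incident non-loop edges is odd. Consider
\begin{equation}\label{graph}
\mathcal A=N^{-\frac12\sum_Bn_B}\sum_\iota c_\iota\,\partial^{(\iota)} .
\end{equation}
Here $\iota$ runs over the injections of the vertices into $\{1,\dots,N\}$, the $c_\iota$ are bounded, and $\partial^{(\iota)}$ is a monomial of bounded order whose odd indices are the images of the odd vertices. We single out three types of components:
\begin{itemize}
\item[(a)] a single non-loop edge with $n_B=4$;
\item[(b)] a unicyclic component with all $n_B=2$;
\item[(c)] a unicyclic component whose cycle is a loop with $n_B=3$, and all other $n_B=2$.
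\end{itemize}

\begin{lem}\label{lem:power}
We always have $\mathcal A\equiv\Op(1)$. If exactly one component has type {\rm(c)} and the others have types {\rm(a)} or {\rm(b)}, then $\mathcal A=\Op(N^{-1/2})$. In every other case in which not all components have types {\rm(a)} or {\rm(b)}, we have $\mathcal A\equiv\Op(N^{-1})$.
\end{lem}

\begin{proof}
A component with $\mathsf v$ vertices and $\mathsf e$ edges contributes a factor $N^x$ to the size, where
\[
x=\mathsf v-\mathsf e-\tfrac12\sum_B(n_B-2)\le\tfrac12 .
\]
Suppose the component has no odd vertex. Then its edges with odd $n_B$ form a subgraph with even degrees. In a tree there are no such edges, so all $n_B\ge4$, and either $x\le-1$ or the type is (a). Otherwise $\mathsf v\le\mathsf e$, and $x>-1$ forces $\mathsf v=\mathsf e$ and $\sum_B(n_B-2)\le1$. A lone edge with odd $n_B$ must be a loop, so the type is (b) or (c). Types (a), (b), (c) have $x=0,0,-\frac12$ respectively.

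If $m\ge1$ components contain odd vertices, then $\mathcal A=\Op(N^{m/2})$ and there are at least $2m$ odd indices. Lemma \ref{lem:odd} gives the exponent $m/2-\max(3/2,m)\le-1$.
\end{proof}

\subsection{The derivative in $s$}

We differentiate the product of mixtures and apply Lemma \ref{lem:site} at each differentiated site. Up to negligible errors, and with the series truncated at a high order,
\begin{equation}\label{flow}
\frac{\dd^K}{\dd s^K}\Lambda_s(F)=\sum_{e_1,\dots,e_K\text{ distinct}}\Lambda\Big(\prod_{l=1}^K\frac{\mathsf M^X_{e_l}-\mathsf M^Z_{e_l}}{\mathsf M_{e_l}}(N^{-1/2}\partial_{e_l})\,F\Big).
\end{equation}
Each series starts at order three off the diagonal, and at order two on it. So the operator in \eqref{flow} is a finite sum of operators \eqref{graph}, with the sites as edges. Lemma \ref{lem:power} proves part (i) of the proposition.

Let $\mathcal D$ be the operator in \eqref{flow} for $K=1$. Its term of type (c) is proportional to $\E h_d^{\otimes3}$. Therefore
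\[
\mathcal D\equiv\frac1{24N^2}\sum_{a<b}\sum\kappa_{\alpha\beta\alpha'\beta'}\partial^\alpha_{ab}\partial^\beta_{ab}\partial^{\alpha'}_{ab}\partial^{\beta'}_{ab}
+\frac1{8N}\sum_a\sum(\Sigma-2I_+)_{\alpha\beta}\partial^\alpha_{aa}\partial^\beta_{aa}+\Op(\eps_N),
\]
where the unmarked sums are over labels. Write $\mathsf t_\alpha=N^{-1}\tr\partial^\alpha$ and $\mathsf t_{\alpha\beta}=N^{-2}\tr\partial^\alpha(\partial^\beta)^T$, and apply Lemma \ref{lem:rot}. The quartic monomial admits nine pairings. Three of them give two traces of length two, and six give one trace of length four. The diagonal monomial gives $\mathsf t_\alpha\mathsf t_\beta+2\mathsf t_{\alpha\beta}$. By the symmetry of $\kappa$,
\[
\mathcal D\equiv\tau_*+\frac1{16}\sum\kappa_{\alpha\beta\alpha'\beta'}\mathsf t_{\alpha\beta}\mathsf t_{\alpha'\beta'}+\frac18\sum(\Sigma-2I_+)_{\alpha\beta}(\mathsf t_\alpha\mathsf t_\beta+2\mathsf t_{\alpha\beta})+\Op(\eps_N).
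\]
Let $u_j$ and $U_j$ be the chosen eigenvectors. Then $(\mathsf t_\alpha)=\sqrt2\sum_ju_j\tau_j$ and $(\mathsf t_{\alpha\beta})=2\sum_jU_j\tau_j$. Since $\var(h_o\cdot Uh_o)=2\|U\|^2_{\rm HS}+\kappa[U,U]$, we also have
\begin{equation}\label{eig}
\kappa[U_j,U_l]=2\theta_j\delta_{jl},\qquad u_j\cdot(\Sigma-2I_+)u_l=2\theta_j\delta_{jl}.
\end{equation}
We conclude that
\begin{equation}\label{D}
\mathcal D\equiv\tau_*+\sum_j\Big(\mu_j\tau_j+\frac{\theta_j}2\tau_j^2\Big)+\Op(\eps_N).
\end{equation}

\subsection{From derivatives to traces}

Write $v_j=v_j(s)$. Let $v_\gamma$ be the product of the $v_j$ over the factors $y_j$ of $\gamma$, counted with multiplicity.

\begin{lem}\label{lem:wick}
There are bounded coefficients $c_{\gamma\gamma'}$ such that
\begin{equation}\label{tri}
T_\gamma\equiv v_\gamma\tau_\gamma+\sum_{|\gamma'|<|\gamma|}c_{\gamma\gamma'}\tau_{\gamma'}+\Op(\eps_N).
\end{equation}
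Moreover, up to $\Op(\eps_N)$,
\begin{equation}\label{low}
Y_*\equiv\tau_*+s\mu_*,\qquad Y_j\equiv v_j\tau_j+s\mu_j,\qquad\wick{y_j^2}\equiv(v_j\tau_j+s\mu_j)^2+s\theta_j .
\end{equation}
\end{lem}

\begin{proof}
Write out the traces in $T_\gamma$ as sums over indices. For fixed indices, apply Lemma \ref{lem:site} with $\Lambda'=\Lambda$ at each site that occurs. By \eqref{wickgen}, the resulting series in $t$ are the derivatives at $\vartheta=0$ of
\[
\exp\big(\log\mathsf M_e(t+\vartheta)-\log\mathsf M_e(t)-\log\mathsf M^Z_e(\vartheta)\big).
\]
We thus get a sum over partitions of the matrix entries in the product into blocks $B$, each supported on one site, and over integers $j_B\ge0$. Put $n_B=|B|+j_B$. A block contributes $j_B$ derivatives at its site, the factor $N^{-n_B/2}/j_B!$, and a cumulant of $\xi_e$ of order $n_B$. When $(|B|,j_B)=(2,0)$, the Gaussian covariance is subtracted from this cumulant. So blocks with $n_B=1$ vanish, and so do off-diagonal blocks of the form $(2,0)$.

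Group the terms by the coincidences among the indices. Let $\mathcal G$ have the distinct indices as vertices and the blocks as edges. Each trace is a closed walk. Hence the odd indices of the derivative are exactly the odd vertices of $\mathcal G$. For the same reason, every bridge $B$ has even $|B|$, and therefore $n_B\ge3$. So Lemma \ref{lem:power} applies. Components of type (c) carry a third cumulant of a diagonal site, which is an entry of $s\E h_d^{\otimes3}$. Up to $\Op(\eps_N)$, only types (a) and (b) remain. A component of type (b) has no bridge, so it is a cycle. This leaves four possibilities.
\begin{itemize}
\item A cycle of blocks $(1,1)$. This is one trace of $\gamma$ with distinct indices, in which each entry has become a derivative.
\item An edge $(2,2)$. This is one trace of length two.
\item An edge $(4,0)$. This replaces one trace of length four, or two of length two, by a constant.
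\item A loop $(2,0)$. This replaces one trace of length two, or two of length one, by a constant.
\end{itemize}
In the remaining derivative each index occurs exactly twice. Lemma \ref{lem:rot} therefore turns it into the corresponding product of traces of $N^{-1}\partial$, whatever its indices are. The sum of the coefficients over $\iota$ factorizes over the components, up to $O(N^{-1})$.

It remains to evaluate the components. Under $\Lambda$ the off-diagonal fourth cumulant is $s\kappa$, and the diagonal covariance is $2I_++s(\Sigma-2I_+)$. A trace of length at least two, taken as a cycle, gives the same trace of $N^{-1}\partial$. By \eqref{eig}, the loop $(1,1)$ for $y_j=y_u$ gives $v_j\tau_j$. The edge $(2,2)$ for $y_j=y_U$ gives $\frac s4\kappa[U,(\mathsf t_{\alpha\beta})]=s\theta_j\tau_j$, and adding the cycle term $\tau_j$ yields $v_j\tau_j$. The last two possibilities lower the degree. This proves \eqref{tri}.

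For \eqref{low} we also need the constants. The loop $(2,0)$ inside $y_j$ gives $s\mu_j$. A block joining two copies of $y_j$ gives $s\theta_j$, by \eqref{eig}. The edge $(4,0)$ in $y_*$ gives $s\mu_*$, because labels whose signs have product $-1$ cancel between $a<b$ and $a>b$.
\end{proof}

\subsection{Conclusion}

Wick's formula shows that $Y_j^2-\wick{y_j^2}-1$ is a combination of the $T_\gamma$ with $|\gamma|\le2$, with coefficients $O(N^{-1})$. Thus \eqref{low} gives
\[
Y_j-s\mu_j\equiv v_j\tau_j+\Op(\eps_N),\qquad(Y_j-s\mu_j)^2-v_j\equiv v_j^2\tau_j^2+\Op(\eps_N).
\]
Comparing \eqref{W} with \eqref{D}, we obtain
\begin{equation}\label{start}
\mathcal D\equiv W_s+\Op(\nu_s^{-2}\eps_N).
\end{equation}

The system \eqref{tri} is triangular, and $v_\gamma\ge\nu_s^{|\gamma|}$. Invert it and combine with Lemma \ref{lem:rot}. Every operator $\mathcal R=\Op(x)$ then satisfies
\[
\mathcal R\equiv\sum_\gamma O(x\nu_s^{-C})\,T_\gamma+\Op(x\nu_s^{-C}N^{-1/2}),
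\]
where the sum is finite and $C$ depends on the order of $\mathcal R$. Apply this $\lceil2D\rceil+2$ times, starting from the remainder in \eqref{start} and always working to precision $N^{-D-1}$. The collected traces define $\eps_NV_s$. The last remainder and all the errors contribute $O(\nu_s^{-C}N^{-D-1}\|F\|_{M,2})$, with $C$ and $M$ depending only on $D$ and the entry laws. We take $\delta\le1/C$ and increase $M$ if necessary. All coefficients are polynomials in $s$ and in the $v_j(s)^{-1}$, hence continuous. This proves part (ii). \qed

\section{Proof of the results for spectral statistics}\label{s:spec}

\subsection{Entries of the linearized resolvent}

Let $P$ be self-adjoint, with a self-adjoint linearization $L$ whose coefficients have size $n$. Put $g(z)=(P(X)-z)^{-1}$ and $G(z)=(L(X)-zJ)^{-1}$. Write $G_{ab}$ for the $n\times n$ block of $G$ at the matrix indices $a,b$. By the Schur complement formula,
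\begin{equation}\label{G}
G(z)=\Pi g(z)\Pi^*+\Pi_0,\qquad\Pi=\binom{I}{-L_{22}^{-1}L_{21}},\qquad\Pi_0=0\oplus L_{22}^{-1}.
\end{equation}
Both $\Pi$ and $\Pi_0=\Pi_0^*$ are polynomials in $X$. We abbreviate $\omega=\omega_{P,E,\ell}$.

\begin{lem}\label{lem:G}
Fix $\delta\in(0,1/10)$. Let $E=O(1)$ and $N^{-1-\delta}\le\ell\le1$. Uniformly over hybrids, with overwhelming probability, the inequality $\omega\le N^\delta$ implies
\[
\max_{a,b}\|G_{ab}(z)\|\le N^{7\delta}\Big(1+\max_i\frac{|\lambda_i-E|+\ell}{|\lambda_i-z|}\Big)\qquad\text{for all }z\notin\{\lambda_i\}.
\]
\end{lem}

\begin{proof}
By (F1) we may assume $\|X^\alpha\|\le C$. Put $\eta_0=\max(\ell,N^{-1+4\delta})$. We first take $z=E+\ii\eta$ with $\eta=2^k\eta_0\le1$. By \eqref{G}, $\|G\|\le C/\eta$ and $\|G\|_{\rm tr}\le CN^{1+\delta}$.

Let $G^{(a)}$ be defined like $G$ after deleting row and column $a$ of each $X^\alpha$, and pad it with zeros. Its norm is also $O(1/\eta)$, and $G-G^{(a)}$ has rank at most $n$. Hence
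\[
\|G-G^{(a)}\|_{\rm tr}\le C/\eta,\qquad\|G^{(a)}\|_{\rm HS}^2\le\|G^{(a)}\|\,\|G^{(a)}\|_{\rm tr}\le CN^{1+\delta}/\eta\le CN^{2-3\delta}.
\]
The Schur complement formula gives
\[
G_{aa}^{-1}=A_0-zJ+\sum_\alpha A_\alpha X^\alpha_{aa}-\sum_{b,c\ne a}\sum_{\alpha,\beta}X^\alpha_{ab}X^\beta_{ca}A_\alpha G^{(a)}_{bc}A_\beta .
\]
Apply (F1) to the quadratic form. Replacing $G^{(a)}$ by $G$ in its conditional mean costs $O(1/(N\eta))$, and so does a rescaled site. We get
\[
G_{aa}^{-1}=A_0-zJ-\frac1N\sum_{b,\alpha}\varsigma_\alpha A_\alpha G_{bb}A_\alpha+\mathcal E_a,\qquad\|\mathcal E_a\|\prec N^{-3\delta/2}.
\]
The main term does not depend on $a$. Since $\sum_b\|G_{bb}\|\le\|G\|_{\rm tr}$, some $b$ satisfies $\|G_{bb}\|\le CN^\delta$. As $\|G_{aa}^{-1}-G_{bb}^{-1}\|\prec N^{-3\delta/2}$, a Neumann series gives $\|G_{aa}\|\le CN^\delta$ for every $a$.

Now $\im G=\Pi(\im g)\Pi^*$, and for real $x$,
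\[
\frac1{|x|+\ell}\le CN^{5\delta}\Big(1+\sum_{\eta=2^k\eta_0\le1}\frac\eta{x^2+\eta^2}\Big).
\]
So the diagonal blocks of $\Pi(|P-E|+\ell)^{-1}\Pi^*$ are $O(N^{6\delta}\log N)$. For general $z$, the claim follows from \eqref{G}, the spectral decomposition of $g(z)$, and Cauchy--Schwarz.
\end{proof}

By (F3), a derivative $\partial_{\mathbf i}$ of order $k\ge1$ of $\log\det(P-z)$ is bounded by $C\max_{a,b}\|G_{ab}(z)\|^k$. Also $\tr g=-\partial_z\log\det(P-z)$. On the event of the lemma, and when $\omega\le N^\delta$, Cauchy's estimate gives
\begin{equation}\label{dg}
|\partial_{\mathbf i}\tr g(z)|\le\frac{CN^{7\delta k}}{|\im z|}\Big(1+\frac{|z-E|+\ell}{|\im z|}\Big)^k .
\end{equation}
Insert this in the Helffer--Sj\"ostrand formula, with an almost analytic extension of order $k+1$ on the scale $\ell$. For $f\in C_c^\infty(\R)$ we get $|\partial_{\mathbf i}\tr f((P-E)/\ell)|\le CN^{7\delta k}$.

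As a smooth substitute for $\omega$ we use
\[
\tilde\omega=\frac1N\int_\ell^\infty\im\tr g(E+\ii\eta)\,\frac{\dd\eta}\eta,\qquad\omega\le\tilde\omega\le2\omega .
\]
By \eqref{dg}, $|\partial_{\mathbf i}\tilde\omega|\le CN^{8\delta k}$. Off the event of the lemma, all these derivatives are bounded by a power of $N(1+\max_\alpha\|X^\alpha\|)$. So the same bounds hold in every $L^q$ after multiplication by $\mathbf 1(\omega\le N^\delta)$.

\subsection{Proof of Theorem \ref{thm:herm}}

Let $\Xi=\prod_m\chi(2N^{-\delta}\tilde\omega_m)$, where $\tilde\omega_m$ is associated with $(P_m,E_m,\ell_m)$. This function is invariant, and it equals $1$ if all $\omega_m\le N^\delta/4$. The preceding bounds give
\begin{equation}\label{reg}
\|F\Xi\|_{M,q}+\|\Xi\|_{M,q}\le CN^{8\delta M}.
\end{equation}
Take $M$ from Theorem \ref{thm:main} and any $\delta<1/(10M)$. Applying that theorem to $1-\Xi$ gives
\[
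\E(1-\Xi(X))=\E\,\rho_N(Z)(1-\Xi(Z))+O(N^{1-D})=O(N^{1-D}),
\]
because $\Xi(Z)=1$ with overwhelming probability and $|\rho_N|\le N^C$. Since $D$ is arbitrary and $\delta$ is arbitrarily small, $\omega_m(X)\prec1$. Now apply Theorems \ref{thm:main} and \ref{thm:explicit} to $F\Xi$, and remove $\Xi$ on both sides. \qed

\subsection{Proof of Theorem \ref{thm:self}}

Let $\tilde F$ be obtained from $\bar F$ by inserting, at each energy $E$, the cutoff $\Xi$ with $\ell=1/N$. Deterministically, $\int_{\mathcal I}\omega\,\dd E\le C\log N$. Hence $|\tilde F-\bar F|\le CN^{-\delta}\log N$. The numbers $c_N$ are bounded, so $H=(\tilde F-c_N)^2$ is bounded, and $\|H\|_M\le CN^{8\delta M}$ by \eqref{reg}. It suffices to show that $\Lambda_1(H)\to0$.

Let $t=1-N^{-\delta'}$ with $\delta'>0$ small, and then take $\delta$ much smaller than $\delta'$. Proposition \ref{pro:score}(i) gives $\Lambda_1(H)=\Lambda_t(H)+o(1)$. Fix a large $R$. Since $\Lambda_t(|Y|^2)\le C$, Lemma \ref{lem:int} gives
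\[
\Lambda_t(H)\le\Lambda_0\big(w_t\,\chi(|Y|^2/R)\,H\big)+C/R+o(1).
\]
Write $Y'=(Y_j)_j$. The weight on the right is at most $C_R\varphi(Y')$, where
\[
\varphi(y)=\chi\Big(\frac{|y|^2}{2R}\Big)\prod_j\frac{q_{j,t}(y_j)}{q_{j,0}(y_j)} .
\]
Under $\Lambda_0$, the vector $Y'$ is a sum of independent centered vectors. Its covariance is $I+O(N^{-1})$, and the third absolute moments of the summands add up to $O(N^{-1/2})$. The function $\varphi$ has standard Gaussian integral at most $1$, and $\|\varphi\|_{C^3}\le C_RN^{C\delta'}$. Lindeberg's bound therefore gives $\Lambda_0(\varphi(Y'))\le1+o(1)$. So it is enough to show that
\[
\psi_N(y)=\E\big[(\bar F(Z)-c_N)^2\,\big|\,Y'(Z)=y\big]\to0\quad\text{locally uniformly in }y .
\]

Write $Z^\alpha=m_\alpha I+\sum_\beta(\Gamma^{1/2})_{\alpha\beta}\hat Z^\beta$. Here $m_\alpha=N^{-1}\tr Z^\alpha$, and $\Gamma$ is the Gram matrix of the traceless parts for the product $N^{-1}\tr AB^T$. By the rotation invariance of Gaussian vectors, the frame $\hat Z$ is independent of $(m,\Gamma)$. Conditioning on $\Gamma\ge I/2$ shows that the norms $\|\hat Z^\alpha\|$ have bounded moments. The pair $(m,\Gamma)$ and the vector $Y'$ determine each other. On bounded sets of $y$, the pair equals $(0,I)+O(1/N)$ and has Lipschitz constant $O(1/N)$. Weyl's inequality gives
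\[
|\bar F(X)-\bar F(X')|\le C\sum_i|\lambda_i-\lambda_i'|\le CN\|P(X)-P(X')\| .
\]
Hence the functions $\psi_N\ge0$ are locally Lipschitz, uniformly in $N$. By assumption $\E\psi_N(Y'(Z))\to0$, and $Y'(Z)$ converges to a law with full support. The locally uniform convergence follows. Letting $N\to\infty$ and then $R\to\infty$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:nonherm}}

Let $L$ be a linearization of $Q$. For $z\in\mathcal C$, let
\[
P_z=\begin{pmatrix}0&Q-z\\(Q-z)^*&0\end{pmatrix}.
\]
The same construction applied to $L-zJ$ gives, after a permutation of blocks, a self-adjoint linearization of $P_z$. Its coefficients are bounded uniformly in $z$, so Lemma \ref{lem:G} holds uniformly in $z$. Let $\omega_z,\tilde\omega_z$ correspond to $P_z$ with $E=0$ and $\ell=N^{-1-\delta}$. Let $\mathcal N$ consist of $N^3$ equally spaced points of $\mathcal C$. Fix an integer $K>M+40/\delta$, and set
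\[
\Xi=\chi\Big(\sum_{z\in\mathcal N}(N^{-\delta/3}\tilde\omega_z)^K\Big).
\]
Then $\Xi=1$ if $\Omega\le N^{\delta/4}$. Singular values are $1$-Lipschitz in $z$. So on the support of $\Xi$ we have $\omega_z\le N^{\delta/2}$ for all $z\in\mathcal C$, and consequently all singular values of $Q-z$ are at least $\ell$. There, Lemma \ref{lem:G} with spectral parameter $0$ bounds the entries of $(L-zJ)^{-1}$ by $3N^{7\delta}$.

Write $z=z_0+R\zeta$. The argument principle and an integration by parts give, for any derivative of positive order,
\[
\partial_{\mathbf i}p_m=-\frac m{2\pi\ii}\oint_{|\zeta|=1}\zeta^{m-1}\,\partial_{\mathbf i}\log\det(L-zJ)\,\dd\zeta .
\]
So derivatives of $p_m$ of order $l$ are $O(N^{7\delta l})$ in every $L^q$ on the support of $\Xi$. For the derivatives of $\Xi$ we use the bound on $\partial_{\mathbf i}\tilde\omega_z$. On the same support, H\"older's inequality gives $\sum_z(N^{-\delta/3}\tilde\omega_z)^{K-l}\le2N^{3l/K}\le2N^{\delta l}$. Altogether, $\|F\Xi\|_M+\|\Xi\|_M\le CN^{9\delta M}$.

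Take $\delta<1/(10M)$, and apply Theorem \ref{thm:main} to $F\Xi$ and to $1-\Xi$. Since $F$ is bounded, this gives the claim with $\delta/4$ in place of $\delta$. \qed

\begin{rem}\label{rem:gin}
For non-degenerate $X$, the variables $\rho_N(Z)$ are uniformly integrable. Indeed, $\rho_N-w_1\to0$ in $L^1$, the weight $w_1$ is bounded where $|Y|^2\le2R'$, and \eqref{main} gives $\Lambda_0\big(\rho_N(1-\chi(|Y|^2/R'))\big)\le C/R'+o(1)$. So for $D>1$ the error in Theorem \ref{thm:nonherm} tends to zero as soon as $\Pb(\Omega(Z)>N^\delta)\to0$.

This holds, for example, when $Q(Z)$ is a complex Ginibre matrix, $|z_0|<1$ is fixed and $R\asymp N^{-1/2}$. The one-point density is at most $N/\pi$. Hence the number of rescaled eigenvalues $\zeta_i$ in $|\zeta|<3$ is tight, and so is their inverse distance to the unit circle. The function
\[
\log^+\Big(N^{-1}\|(Q-z)^{-1}\|_{\rm tr}\prod_i\frac{|\zeta-\zeta_i|}6\Big)
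\]
is subharmonic in that disc. On the unit circle it is thus bounded by a constant times the average of $\log^+(N^{-1}\|(Q-z)^{-1}\|_{\rm tr})$ over the disc. This average has mean $o(\log N)$, by the local law of \cite{AEK} and the bound $\Pb(\sigma_{\min}(Q-z)\le x/N)\le x^2$ of \cite{BKMS}.
\end{rem}

\section{The lower bound -- Proof of Theorem \ref{thm:lower}}\label{s:lower}

Suppose $\mathcal X=1$. By polarization there is $u$ with $\E(u\cdot h_d)^3\ne0$. Let $F=\sin(\sum_\alpha u_\alpha\tr X^\alpha)$. The weight $w_1$ is even under $Z\mapsto-Z$, so $\E\,w_1(Z)F(Z)=0$. On the other hand, by the independence of the diagonal sites,
\[
\E F(X)=\im\big(\E e^{\ii u\cdot h_d/\sqrt N}\big)^N=-\frac{\E(u\cdot h_d)^3}{6\sqrt N}\,e^{-u\cdot\Sigma u/2}+O(N^{-1}).
\]

For the second claim, take one symmetric matrix with $h_o$ Gaussian and $h_d=\pm\sqrt2$. Then $w_1$ is just the cutoff, so $\E|w_1(Z)-1|=O(N^{-2})$ for large $A$. For $F=\cos\tr X$ we have $\E F(Z)=e^{-1}$, whereas
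\[
\E F(X)=\big(\cos\sqrt{2/N}\big)^N=e^{-1}\Big(1-\frac1{3N}+O(N^{-2})\Big).
\]
This proves the theorem. \qed

\begin{rem}
Invariance cannot be dropped from Theorem \ref{thm:main}. Take one symmetric matrix, and $\phi\in C_c^\infty(\R)$ equal to $x^4$ near zero. Then $F=\cos\sum_{a<b}\phi(X_{ab})$ has bounded derivatives, and $\E F(X)\to\cos(\E h_o^4/2)$. But $\E\,\rho_N(Z)F(Z)\to\cos(3/2)$.
\end{rem}

\appendix

\section{Proof of Lemma \ref{lem:mom}}

We may assume that $q$ is even. A derivative $\partial_{\mathbf i}T_\gamma$ is a bounded linear combination of Wick products. Each is a product of closed walks and of open walks whose endpoints are indices in $\mathbf i$, summed over the remaining indices. Call an index \emph{pinned} if it belongs to $\mathbf i$ or to the rescaled site of the hybrid.

By \eqref{wickgen}, the expectation of a product of $q$ such Wick products is a sum over partitions of all their entries into blocks. Each block $B$ lies on one site, has $|B|\ge2$, and contributes a joint cumulant of size $O(N^{-|B|/2})$. For a pair inside one Wick product, the Gaussian covariance is subtracted. Such a pair therefore vanishes at an off-diagonal site that is not rescaled.

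Group the terms by the coincidences among all indices, including the pinned ones. Form the multigraph whose edges are the blocks. Each edge contributes $O(N^{-1})$, and each unpinned vertex contributes at most $N$. A component that contains a pinned vertex or a cycle has at most as many unpinned vertices as edges. It contributes $O(1)$.

Any other component is a tree covered by closed walks. Each walk crosses each of its edges an even number of times. A block of size two therefore comes from a single walk, and vanishes. So all its blocks have size at least four, and a tree with $\mathsf e\ge1$ edges contributes $O(N^{\mathsf e+1-2\mathsf e})=O(1)$. \qed

\section{Proof of Lemma \ref{lem:tail}}

We use Freedman's inequality \cite{Fre} in the following form. For martingale differences $\Delta_a$ with predictable quadratic variation $\mathcal Q$,
\[
\Pb\Big(\Big|\sum_a\Delta_a\Big|\ge x,\ \mathcal Q\le v,\ \max_a|\Delta_a|\le c\Big)\le2\exp\Big(-\frac{x^2}{2v+2cx}\Big).
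\]
It follows from the usual statement, applied to the supermartingale differences $\pm\Delta_a\mathbf 1(\pm\Delta_a\le c)$. We take $c=N^{-1/4}$ and $x$ a large multiple of $\sqrt{\log N}$. It then suffices to write each coordinate of $Y$, with overwhelming probability, as $O(1)$ plus a martingale with $\mathcal Q=O(1)$ and $\Delta_a\prec N^{-1/2}$.

Each $Y_j$ is a sum of independent terms over the sites, with bounded mean and variance. Each centered term is $\prec N^{-1/2}$, so the claim is immediate.

For $Y_*$, split the sum according to the number of distinct indices. The terms with at most two indices have total absolute value at most $CN^{-2}\sum_{a,b}(1+|\xi_{ab}|^4+|\xi_{aa}|^4)$. This is $O(1)$ with overwhelming probability. There are $O(N^3)$ terms with three indices. Each is $N^{-2}$ times a product of centered polynomials at distinct sites, and each set of sites occurs a bounded number of times. Iterating Burkholder's inequality bounds their sum by $O(N^{-1/2})$ in every $L^q$.

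Let $\Delta_a$ be the sum of the terms with four distinct indices, the largest being $a$. Then
\[
\Delta_a=\sum_{\alpha,\beta}\ \sum_{b,d<a,\ b\ne d}X^\alpha_{ab}X^\beta_{ad}\,\mathsf m^{\alpha\beta}_{bd}.
\]
Here $\mathsf m^{\alpha\beta}$ is a bounded combination of products of two upper left $(a-1)\times(a-1)$ minors, with their diagonals removed. These are martingale differences for the filtration generated by the minors. By (F1), $\|\mathsf m^{\alpha\beta}\|^2_{\rm HS}\le CN$ with overwhelming probability. Hence each conditional variance is $O(1/N)$, and $\Delta_a\prec N^{-1/2}$. \qed

\end{document}
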